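\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\dd{\mathrm{d}}
\newcommand\pl{\partial}
\newcommand\db{\bar\partial}
\newcommand\vep{\varepsilon}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\CG{\mathcal{G}}
\newcommand\CU{\mathcal{U}}
\newcommand\CV{\mathcal{V}}
\newcommand\CP{\mathcal{P}}
\newcommand\bx{\mathbf{x}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Minimizers with singular sets of positive measure]{Calibrated Minimizers of Elliptic Integrands\\ with Singular Sets of Positive Measure}
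\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost everywhere regularity fails for integral currents that minimize a smooth elliptic integrand in higher codimension. For every $n\geq2$ and $N\geq n+9$, we construct a translation-invariant, even, uniformly convex $C^\infty$ integrand on $n$-planes in $\R^N$, arbitrarily close to area, and a current that is the unique minimizer for its boundary and whose interior singular set has positive $n$-dimensional measure. In particular, Almgren's bound on the dimension of the singular set does not survive smooth perturbations of the area integrand. The current consists of two copies of a minimal graph, pulled apart by a solution of a Beltrami system without unique continuation. It is calibrated by the closed form that Tsai and Wang attach to the graph, plus a K\"ahler form. The Gauss map of the graph converts the variable coefficients of the system into an integrand that depends only on the tangent plane.
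\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Plateau problem is how large the singular set of a solution can be. For area the answer is known. By Almgren's theorem \cite{Almgren-00, DS}, the interior singular set of an $n$-dimensional area-minimizing integral current has Hausdorff dimension at most $n-2$. When $n=2$ it is discrete \cite{Chang, DSS}. These results rest on monotonicity formulas that are special to area.

Much less is known for a general smooth elliptic integrand. The theory of Almgren \cite{Almgren-68} and Federer \cite[5.3.16]{Federer}, later reworked in \cite{Bombieri, SS}, shows that the regular points are dense. In codimension one, Schoen, Simon and Almgren \cite{SSA} proved that the singular set is $\mathcal H^{n-2}$-null. In higher codimension a minimizer cannot be split into ordered sheets of multiplicity one. To our knowledge, it has remained open since \cite{Almgren-68, Federer} whether its singular set must be $\mathcal H^n$-null. Goering and Skorobogatova \cite{GS} found singular sets of positive measure for \emph{almost} minimizers of area, which need not satisfy an Euler--Lagrange equation.

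In this paper we answer the question in the negative, for exact minimizers of $C^\infty$ integrands with constant coefficients.

One ingredient of our calibration comes from Tsai and Wang \cite{TW}. For a minimal graph of any codimension, they pull back a tautological form on the Grassmannian by the Gauss map and obtain a closed form $\Theta(F)$. Minimality among all currents then follows from a pointwise inequality on planes. We keep the closed form, add a K\"ahler form in new variables, and change the integrand against which the pointwise inequality is tested. The Gauss map also plays a second role here. Where it is injective, the tangent plane determines the position on the graph. An integrand with constant coefficients can therefore impose a system with \emph{prescribed variable coefficients} on the new variables, and we prescribe one for which unique continuation fails.

We begin by fixing the terminology.

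\begin{defn}
A \emph{uniformly convex integrand} is a norm $\Psi$ on $\Lambda_n\R^N$ that is smooth away from the origin and such that $\Psi-\frac12|\cdot|$ is convex. It is \emph{$(k,\vep)$-close to area} if $\|\Psi-1\|_{C^k}<\vep$ on the unit sphere of $\Lambda_n\R^N$.
\end{defn}

Such an integrand is even, independent of position, and elliptic in the sense of \cite[5.1.2]{Federer}. All currents below have compact support, and $\Psi(T)=\int\Psi(\vec T)\,\dd\|T\|$.

\begin{defn}
An integral $n$-current $T$ is the \emph{unique $\Psi$-minimizer} for its boundary if $\Psi(T)<\Psi(S)$ for every integral current $S\neq T$ in $\R^N$ with $\pl S=\pl T$. The set $\Sing T$ consists of the points of $\spt T\setminus\spt\pl T$ near which $\spt T$ is not an embedded $C^1$ submanifold of dimension $n$.
\end{defn}

Our result for surfaces reads as follows.

\begin{thm}\label{thm:surface}
Let $K_1,K_2\subset[-\frac12,\frac12]$ be compact, with $K_1$ nowhere dense. For every $k\geq2$ and $\vep>0$, there are a uniformly convex integrand $\Psi$ on $\Lambda_2\R^{19}$, $(k,\vep)$-close to area, and two disjoint smooth oriented Jordan curves that bound a unique $\Psi$-minimizer $T$. The current $T$ is the sum of two smooth embedded disks, and $\Sing T$ is the image of $K_1\times K_2$ under a smooth embedding of a disk.
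\end{thm}

For example, $\Sing T$ can be a Cantor set of positive area. In all dimensions, the singular set can carry nearly all the mass.

\begin{thm}\label{thm:main}
Let $n\geq2$, $N\geq n+9$, $k\geq2$ and $\vep>0$. There are a uniformly convex integrand $\Psi$ on $\Lambda_n\R^N$, $(k,\vep)$-close to area, and a nonzero integral current $T$ that is the unique $\Psi$-minimizer for its boundary and satisfies
\[
\|T\|(\Sing T)\geq(1-\vep)\,\mathbf M(T).
\]
In particular, $\mathcal H^n(\Sing T)>0$.
\end{thm}

Both theorems come from doubling a minimal graph. Let $D_r\subset\C$ be the open disk of radius $r$ about the origin, let $D=D_1$, and write $z=t+is$.

\begin{defn}\label{defn:admissible}
Let $\Omega\subset\R^2$ be open and convex, and let $F:\Omega\to\R^m$ be a smooth map whose graph $\Sigma$ is minimal. Let $X(z)=(x(z),F(x(z)))$ be an orientation-preserving conformal embedding of a neighborhood of $\overline D$ into $\Sigma$. We call $(F,X)$ an \emph{admissible disk} if
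\begin{enumerate}
\item the singular values of $\dd F$ satisfy $\lambda_1\lambda_2<1$ on $\Omega$, where $\lambda_2=0$ if $m=1$;
\item the Gauss map $z\mapsto \dd F|_{x(z)}$ is an injective immersion on $\overline D$.
\end{enumerate}
\end{defn}

After a rotation, every minimal surface in Euclidean space contains an admissible disk around each point of nonzero curvature. For a smooth map $v:\overline D\to\C^d$, put
\[
Y_v(z,q)=(X(z),v(z),q),\qquad (z,q)\in Q=\overline D\times[0,1]^{n-2},
\]
and define the current
\[
T_v=(Y_0)_\#[\![Q]\!]+(Y_v)_\#[\![Q]\!]\quad\text{in }\R^N,\qquad N=n+m+2d.
\]

\begin{thm}\label{thm:doubling}
Fix an admissible disk, integers $n\geq2$, $d\geq1$, $k\geq2$, and $\vep>0$. There is $\vep'>0$ with the following property. Suppose that $A:D_2\to\C^{d\times d}$ and $v:D_2\to\C^d$ are smooth and
\begin{equation}\label{eqn:Beltrami}
\db v=A\,\pl v,\qquad \|A\|_{C^k}+\|v\|_{C^1}<\vep'.
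\end{equation}
Then $T_v$ is the unique $\Psi$-minimizer for its boundary, for some uniformly convex integrand $\Psi$ that is $(k,\vep)$-close to area.
\end{thm}

The singular set of $T_v$ is determined by the zero set of $v$. We show in Theorem~\ref{thm:zero-set} that, when $d=4$, the zero set can be $\{\re z\in K\}$ for any closed $K\subset\R$.

Several ideas are borrowed. The failure of unique continuation for smooth elliptic equations with multiple characteristics is due to Pli\'s \cite{Plis-60, Plis-61} and Cohen \cite{Cohen}; see also \cite[\S13.6]{Hormander}. Section~\ref{sec:Beltrami} adapts their method of gluing exponential solutions. What we need in addition is a solution that vanishes on both sides of an arbitrarily thin strip, with arbitrarily small coefficients. The strategy of choosing the minimizer first and then building the integrand near its gradient image, with the help of a null Lagrangian, appears in the work of \v Sver\'ak and Yan \cite{SY}. De Lellis, De Philippis and Hirsch \cite{DDH} perturb the ambient metric to calibrate a given surface.\footnote{A smooth metric cannot produce our examples, since Almgren's theorem applies to it. If $\Sigma$ is a holomorphic curve in $\C^2$, the K\"ahler form can replace $\Theta(F)$ in our construction. The form of \cite{TW} is what allows every admissible disk, including those in $\R^3$, which give the dimensions stated above.}

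Section~\ref{sec:form} introduces the closed form. Section~\ref{sec:Beltrami}, which is independent of the others, constructs the Beltrami system. In Section~\ref{sec:comass} we define the integrand and prove the comass inequality. Section~\ref{sec:singular} establishes uniqueness and completes the proofs of the three theorems.

\section{A Closed Form Associated with a Doubled Graph}\label{sec:form}

Fix an admissible disk, with $F=(f_1,\dots,f_m)$. We use coordinates
\[
\bx=(x,y,w,q)\in\R^2\times\R^m\times\C^d\times\R^{n-2}=\R^N.
\]
Let $\omega$ be the K\"ahler form of $\C^d$, and let $\dd q=\dd q_1\wedge\dots\wedge\dd q_{n-2}$, which is $1$ if $n=2$. Let $\Gr$ be the manifold of unit simple $n$-vectors in $\R^N$.

\subsection{The form of Tsai and Wang}

Let $g_{jk}$ be the induced metric of $\Sigma$, with inverse $g^{jk}$ and determinant $g$. Put $Z_\alpha=\sum_{j,k}\sqrt g\,g^{jk}(\pl_kf_\alpha)\,\pl/\pl x_j$.

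\begin{prop}[{\cite[Sections 2 and 3]{TW}}]\label{prop:TW}
The $2$-form
\[
\Theta(F)=\sqrt g\,\bigl(\tr(g^{jk})-1\bigr)\,\dd x_1\wedge\dd x_2+\sum_{\alpha=1}^m\dd y_\alpha\wedge\iota_{Z_\alpha}(\dd x_1\wedge\dd x_2)
\]
on $\Omega\times\R^m$ is closed. At $(x,y)$ it equals
\[
\theta^1\wedge\theta^2-\lambda_1\lambda_2\,\theta^3\wedge\theta^4,
\]
where the $\theta^i$ are orthonormal and $\theta^1\wedge\theta^2$ is dual to the oriented tangent plane of $\Sigma$ at $(x,F(x))$. The second term is absent if $m=1$.
\end{prop}

Suppose that unit vectors $a=a'+a''$ and $b=b'+b''$ are decomposed along an orthogonal splitting. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:CS}
|a'||b'|+|a''||b''|\leq1.
\end{equation}
Since $\lambda_1\lambda_2<1$, it follows that $\Theta(F)$ has comass one. Moreover, the oriented tangent plane of $\Sigma$ is the only unit plane on which it takes the value one.

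\subsection{The definition of $\Phi$}

Choose a compact convex set $\Omega'\subset\Omega$ whose interior contains $x(\overline D)$. Let $R:\R^2\to\Omega'$ be a mollification, with a small radial kernel, of the nearest point projection onto $\Omega'$. Then $R$ is the identity near $x(\overline D)$, and $\dd R$ is symmetric with $0\leq\dd R\leq\mathbf I$. Extend $R$ by the identity on $\R^m$.

\begin{defn}
Define a closed $n$-form with bounded coefficients on $\R^N$ by
\[
\Phi=\bigl(R^*\Theta(F)+\omega\bigr)\wedge\dd q.
\]
\end{defn}

We will bound $\Phi$ by a function of the plane alone. For $\xi\in\Gr$, define a $2$-vector $\eta$ in $\R^{2+m}\times\C^d$ by requiring $\alpha(\eta)=(\alpha\wedge\dd q)(\xi)$ for every $2$-form $\alpha$ on that space. Let $\pi$ be the projection onto $\R^{2+m}$, and set
\begin{equation}\label{eqn:gamma}
\gamma(\xi)=|\pi\eta|+\omega(\eta).
\end{equation}
The function $\gamma$ is smooth on the graph chart
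\[
\CV=\{\xi\in\Gr:(\dd x_1\wedge\dd x_2\wedge\dd q)(\xi)>0\}.
\]
Let $\CG_v\subset\CV$ be the compact set of oriented tangent planes of $Y_v$.

\begin{lem}\label{lem:form}
\leavevmode
\begin{enumerate}
\item $\Phi_\bx(\xi)\leq\gamma(\xi)\leq1$ for all $\bx\in\R^N$ and $\xi\in\Gr$.
\item For every $v$, $\Phi=\gamma$ on the oriented tangent planes of $Y_v$, at their base points.
\item $\gamma(\xi)=1$ if $\xi$ is the oriented product of the image of $(\dd X_z,\alpha\,\dd z)$ with $\R^{n-2}$, where $\alpha\in\C^d$.
\item There are $\delta>0$ and a neighborhood $\CU\subset\CV$ of $\CG_0$ such that $\Phi_\bx(-\xi)\leq1-\delta$ for all $\bx\in\R^N$ and $\xi\in\CU$.
\end{enumerate}
\end{lem}

\begin{proof}
The plane $\xi$ has an oriented orthonormal basis $e_1,\dots,e_n$ with $e_1,e_2\in\R^{2+m}\times\C^d$, and then $\eta=\dd q(e_3,\dots,e_n)\,e_1\wedge e_2$. Thus $\eta$ is simple and $|\eta|\leq1$. Now \eqref{eqn:CS} gives $\gamma\leq1$. Since $R^*\Theta(F)$ has comass at most one, (1) follows.

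In (2), $R$ is the identity near the base point, and $\pi\eta$ is a positive multiple of the tangent plane of $\Sigma$. Hence $\Theta(F)(\pi\eta)=|\pi\eta|$.

In (3), the vectors $(X_t,\alpha)$ and $(X_s,i\alpha)$ are orthogonal, and each has squared length $|X_t|^2+|\alpha|^2$. On their wedge product, the two terms of \eqref{eqn:gamma} equal $|X_t|^2$ and $|\alpha|^2$.

For (4), let $\xi\in\CG_0$. Then $\eta$ is a unit tangent plane of $\Sigma$, and
\[
\Phi_\bx(-\xi)=\Theta(F)|_{x'}(-L\eta),
\]
where $x'\in\Omega'$, $L=L_0\oplus\mathbf I$, and $L_0$ is symmetric with $0\leq L_0\leq\mathbf I$. We have $|L\eta|\leq1$ and $(\dd x_1\wedge\dd x_2)(-L\eta)\leq0$. So $-L\eta$ is not an oriented tangent plane of $\Sigma$, and the displayed value is less than one. The triples $(x',L_0,\xi)$ just described form a compact set, so the value is at most $1-2\delta$ for some $\delta>0$. Since $\Phi$ is bounded, (4) follows.
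\end{proof}

\section{A Beltrami System without Unique Continuation}\label{sec:Beltrami}

The aim of this section is the following result.

\begin{thm}\label{thm:zero-set}
Let $K\subset\R$ be closed, $k\geq1$ and $\vep>0$. There are smooth maps $A:D_2\to\C^{4\times4}$ and $v:D_2\to\C^4$ such that
\[
\db v=A\,\pl v,\qquad\|A\|_{C^k}+\|v\|_{C^k}<\vep,\qquad\{v=0\}=\{z\in D_2:\re z\in K\}.
\]
\end{thm}

\subsection{A solution supported in a strip}

We first treat a single component of $\R\setminus K$, allowing a term of order zero.

\begin{lem}\label{lem:strip}
Let $I\subset\R$ be a bounded open interval, $k\geq1$ and $\vep>0$. There are smooth maps $A,B:\C\to\C^{4\times4}$ and $u:\C\to\C^4$ that vanish for $t\notin I$, such that $u\neq0$ for $t\in I$ and
\[
\db u=A\,\pl u+Bu,\qquad\|A\|_{C^k}+\|B\|_{C^k}+\|u\|_{C^k(D_3)}<\vep.
\]
\end{lem}

\begin{proof}
Since $\vep$ is arbitrary, a translation and a dilation reduce us to $I=(-\frac\pi2,\frac\pi2)$. The construction depends on a large parameter $\mu$. Throughout, $o(1)$ denotes a quantity that tends to zero as $\mu\to\infty$, uniformly in all other variables. The constants $C_l$ depend only on $l$.

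\smallskip
\textit{Step 1: the operator.}
On $I$, define
\[
h=\tan t,\qquad\zeta=\mu(i-\sinh h),\qquad\nu=|\zeta|=\mu\cosh h.
\]
Then $\nu\geq\mu$, $\zeta'=-\nu h'$, and $h'=1+h^2\leq C(\log\nu)^2$. If $f$ is a fixed product of powers of $\nu$, $\zeta$ and $h'$, then $|f^{(l)}|\leq C_l(h')^l|f|$. Put
\[
a=\frac{\nu^{15/16}}{\zeta},\qquad b=\frac{\nu^{-17/16}}{2h'}.
\]
It follows that
\begin{equation}\label{eqn:coeff}
|a^{(l)}|+|b^{(l)}|+|(b\zeta)^{(l)}|\leq C_l\,\nu^{-1/20}\qquad\text{for all }l\geq0.
\end{equation}
Let $D_s=-i\pl_s=\pl-\db$, and define $\CP u=2\db u-A_0D_su-B_0u$, where
\[
A_0=\begin{bmatrix}0&a&0&0\\0&0&a&0\\0&0&0&a\\-b&0&0&0\end{bmatrix},\qquad
B_0=\begin{bmatrix}0&0&0&0\\0&0&0&0\\0&0&0&0\\b\zeta&0&0&0\end{bmatrix}.
\]

\smallskip
\textit{Step 2: exact solutions.}
The function $\tau(t)=\int_0^t\nu^{1/2}$ is a diffeomorphism from $I$ onto $\R$. For $j\in\mathbb Z$, let $\nu_j$ be the value of $\nu$ at $\tau=j$, and let $\zeta_j$ be the value of $\zeta$ at $\tau=j+2$. Set $\Lambda_j=\nu_j^{1/16}$. We work on the window where $\sigma=\tau-j$ lies in $[-1,1]$.

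The logarithmic $\tau$-derivatives of $\nu$, $\zeta$ and $h'$ are bounded by $h'\nu^{-1/2}=o(1)$. On a $\tau$-interval of length three, each of these functions is therefore constant up to a factor $1+o(1)$. As $\dd\zeta/\dd\tau=-\nu^{1/2}h'$, we obtain on the window
\begin{equation}\label{eqn:tuning}
\zeta-\zeta_j=(1+o(1))\,(2-\sigma)\,\nu^{1/2}h'.
\end{equation}

The map $u_j=e^{\zeta_jz}p(t)$ satisfies $\CP u_j=0$ exactly when
\begin{equation}\label{eqn:ODE}
p_r'=a\zeta_j\,p_{r+1}\quad(r=1,2,3),\qquad p_4'=b(\zeta-\zeta_j)\,p_1.
\end{equation}
Put $\rho(\sigma)=(1-\sigma/2)^{1/4}$. By \eqref{eqn:tuning}, this system has the form
\[
\frac{\dd p_r}{\dd\sigma}=(1+o(1))\,\nu_j^{7/16}p_{r+1},\qquad
\frac{\dd p_4}{\dd\sigma}=(1+o(1))\,\nu_j^{-17/16}\rho^4\,p_1.
\]
The substitution $p_r=\nu_j^{-3(r-1)/8}\tilde p_r$ turns it into
\[
\frac{\dd\tilde p}{\dd\sigma}=\Lambda_j\bigl(M(\sigma)+o(1)\bigr)\tilde p,\qquad
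M=\begin{bmatrix}0&1&0&0\\0&0&1&0\\0&0&0&1\\\rho^4&0&0&0\end{bmatrix}.
\]
The eigenvalues of $M$ are $\beta=\rho,i\rho,-\rho,-i\rho$, with eigenvectors $(1,\beta,\beta^2,\beta^3)$. This eigenbasis depends smoothly on $\sigma\in[-1,1]$ and is independent of $j$ and $\mu$. Let $c=(c_0,\hat c)\in\C\times\C^3$ be the coordinates of $\tilde p$ in it. Since $\Lambda_j\geq\mu^{1/16}$,
\[
\frac{\dd c}{\dd\sigma}=\Lambda_j\bigl(\diag(\rho,i\rho,-\rho,-i\rho)+\mathcal R\bigr)c,\qquad|\mathcal R|\leq\kappa,
\]
for a number $0<\kappa=o(1)$.

Take the solution with $c=(1,0)$ at $\sigma=-1$. It remains in the cone $|\hat c|<4\kappa|c_0|$. Indeed, $\rho>3/4$, so at a first boundary point we would have
\[
\frac{\dd}{\dd\sigma}\bigl(4\kappa|c_0|-|\hat c|\bigr)\geq\Lambda_j\kappa\bigl(4\rho|c_0|-(1+4\kappa)|c|\bigr)>0,
\]
which is impossible. Consequently,
\begin{equation}\label{eqn:direction}
\begin{gathered}
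\frac{\dd}{\dd\sigma}\log|c_0|=\Lambda_j(\rho+o(1)),\\
|p|=(1+o(1))|c_0|,\qquad\frac{p_2}{p_1}=\nu_j^{-3/8}(\rho+o(1)).
\end{gathered}
\end{equation}

We compare all these solutions with one envelope,
\[
E(t)=\int_0^t\bigl(\re\zeta+\nu^{9/16}\bigr).
\]
By \eqref{eqn:tuning}, $\nu^{-1/2}|\zeta-\zeta_j|\leq4h'=o(1)\Lambda_j$. Hence
\[
\frac{\dd}{\dd\sigma}\bigl(t\re\zeta_j+\log|c_0|-E\bigr)=\Lambda_j\bigl(\rho-1+o(1)\bigr).
\]
Every $\zeta_j$ has imaginary part $\mu$. After multiplying $u_j$ by a constant, we therefore have
\begin{equation}\label{eqn:size}
|u_j|=\exp\Bigl(E(t)-\mu s+\Lambda_j\bigl(G(\sigma)+o(1)\bigr)\Bigr),\qquad G(\sigma)=\int_0^\sigma(\rho-1).
\end{equation}
Here $G(0)=G'(0)=0$, and $-G''=\frac18(1-\sigma/2)^{-3/4}$ lies between $\frac1{11}$ and $\frac29$. Thus
\begin{equation}\label{eqn:G}
-\frac{\sigma^2}{9}\leq G(\sigma)\leq-\frac{\sigma^2}{22}\qquad\text{for }|\sigma|\leq1.
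\end{equation}
Finally, differentiating \eqref{eqn:ODE} and using \eqref{eqn:coeff} gives
\begin{equation}\label{eqn:derivs}
|\nabla^lu_j|\leq C_l\,\nu^l|u_j|.
\end{equation}

\smallskip
\textit{Step 3: gluing.}
Fix a smooth function $\chi$ that equals one on $[-\frac34,\frac34]$ and is supported in $[-\frac78,\frac78]$. Define
\[
u=\sum_{j\in\mathbb Z}\chi(\tau-j)\,u_j\qquad\text{for }t\in I.
\]
The $l$-th $t$-derivative of $\chi(\tau-j)$ is bounded by $C_l\nu^l$.

Where $j\leq\tau\leq j+1$, only $u_j$ and $u_{j+1}$ contribute, and at least one of their coefficients equals one. By \eqref{eqn:direction}, the ratios of their second to their first components are
\[
\nu_j^{-3/8}\bigl(\rho(\sigma)+o(1)\bigr)\qquad\text{and}\qquad\nu_j^{-3/8}\bigl(\rho(\sigma-1)+o(1)\bigr).
\]
For large $\mu$ these differ. The two vectors are then linearly independent, and so $u\neq0$ for all $t\in I$.

For fixed $\mu$ and $t$ near an endpoint of $I$, the function $E$ decreases toward that endpoint, and $|E'|\geq\nu/2\geq|(\nu^{1/2})'|$. Hence $E\leq C(\mu)-\nu^{1/2}$. By \eqref{eqn:size}--\eqref{eqn:derivs}, all derivatives of $u$ tend to zero at the edges of the strip, locally uniformly in $s$. Thus $u$ extends by zero to a smooth map on $\C$.

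\smallskip
\textit{Step 4: absorbing the error.}
We have
\[
\CP u=\sum_j\nu^{1/2}\chi'(\tau-j)\,u_j.
\]
Where the $j$-th term is nonzero, $|\tau-j|\geq\frac34$, and $|\tau-j'|\leq\frac14$ for one of the neighbors $j'=j\pm1$. There $u=u_{j'}+\chi(\tau-j)u_j$. Since $\frac9{352}-\frac1{144}>\frac1{60}$, equations \eqref{eqn:size} and \eqref{eqn:G} give, for large $\mu$,
\[
|u_j|\leq\exp\bigl(-\nu^{1/16}/60\bigr)\,|u_{j'}|.
\]
In particular, $|u|\geq\frac12|u_{j'}|$ there. Define the matrix
\[
V=\frac{(\CP u)\,u^*}{|u|^2},\qquad\text{so that}\qquad\CP u=Vu.
\]
By \eqref{eqn:derivs} and the Leibniz rule,
\begin{equation}\label{eqn:V}
|\nabla^lV|\leq C_l\,\nu^{l+1}\exp\bigl(-\nu^{1/16}/60\bigr)\qquad\text{for }t\in I,\ s\in\R.
\end{equation}
Recall that $\nu\geq\mu$, and that $\nu\to\infty$ at the endpoints of $I$. By \eqref{eqn:coeff} and \eqref{eqn:V}, the matrices $A_0$, $B_0$ and $V$ extend smoothly by zero, and their $C^k$ norms tend to zero as $\mu\to\infty$. The equation $\CP u=Vu$ is the required system, with
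\[
A=(2\mathbf I+A_0)^{-1}A_0,\qquad B=(2\mathbf I+A_0)^{-1}(B_0+V).
\]
It remains to fix a large $\mu$ and multiply $u$ by a small positive constant.
\end{proof}

\subsection{Removing the term of order zero}

\begin{proof}[Proof of Theorem~\ref{thm:zero-set}]
We may add $\{|t|\geq3\}$ to $K$. Then $\R\setminus K$ is a union of disjoint bounded open intervals $I_1,I_2,\dots$. Let $\vep_0>0$ be small. Apply Lemma~\ref{lem:strip} to $I_j$ with order $k+2+j$ and bound $2^{-j}\vep_0$, and sum over $j$. The sums converge in every $C^l(D_3)$, and each summand vanishes with all its derivatives outside its own open strip. We obtain smooth $A$, $B$ and $u$ on $D_3$ with
\[
\db u=A\,\pl u+Bu,\qquad\|A\|_{C^{k+2}}+\|B\|_{C^{k+2}}\leq\vep_0,\qquad\{u=0\}=\{t\in K\}.
\]

Let $\tilde A$ and $\tilde B$ be the products of $A$ and $B$ with a fixed cutoff function that is supported in $D_3$ and equals one on $D_2$. Let $\mathcal C$ be the Cauchy transform, so that $\db\,\mathcal Cf=f$. It maps $W^{k+2,2}$ functions supported in $\overline{D_3}$ boundedly into $W^{k+3,2}(D_3)$. For small $\vep_0$, a Neumann series gives a matrix-valued solution of
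\[
f=\tilde A\,\pl\,\mathcal Cf+\tilde B\,\mathcal Cf+\tilde B,\qquad\|f\|_{W^{k+2,2}}\leq C\vep_0.
\]
Put $H=\mathbf I+\mathcal Cf$. Then $\|H-\mathbf I\|_{C^k(D_3)}\leq C\vep_0$, so $H$ is invertible, and
\[
\db H=A\,\pl H+BH\qquad\text{on }D_2.
\]
By elliptic regularity, $H$ is smooth. The map $v=H^{-1}u$ has the same zeros as $u$ and satisfies $\db v=(H^{-1}AH)\,\pl v$ on $D_2$. Both $v$ and $H^{-1}AH$ have $C^k$ norm at most $C\vep_0$.
\end{proof}

\section{The Integrand and the Comass Inequality}\label{sec:comass}

We now turn the matrix $A$ into a function on the Grassmannian.

A plane in $\CV$ is the graph over $\R^n=\R^2\times\R^{n-2}$ of a pair $(P,U)$ of real linear maps $P:\R^n\to\R^m$ and $U:\R^n\to\C^d$. Let $\Gamma(z)$ be $\dd F|_{x(z)}$, extended by zero on $\R^{n-2}$. By Definition~\ref{defn:admissible}, $\Gamma$ embeds a neighborhood of $\overline D$. A tubular neighborhood of its image therefore gives a smooth map $P\mapsto\mathbf z(P)\in D_2$, defined near $\Gamma(\overline D)$, such that
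\[
\mathbf z(\Gamma(z))=z\qquad\text{for }z\in\overline D.
\]
Shrink the neighborhood $\CU$ of Lemma~\ref{lem:form} so that $\mathbf z(P)$ is defined, and lies in the domain of $X$, for all $(P,U)\in\CU$. Fix $\chi_0\in C_c^\infty(\CU)$ with $\chi_0=1$ near $\CG_0$. None of these choices involves $A$ or $v$.

For $(P,U)\in\CU$ and $z=\mathbf z(P)$, write
\[
U\circ\dd x_z=\alpha\,\dd z+\beta\,\dd\bar z,\qquad\alpha,\beta\in\C^d.
\]
Then $P$, $\alpha$, $\beta$ and $U|_{\R^{n-2}}$ are smooth coordinates on $\CU$.

\begin{defn}\label{defn:integrand}
Let $\varphi_A:\Gr\to\Gr$ be the identity outside $\CU$. On $\CU$, let it replace $\beta$ by $\beta-\chi_0A(\mathbf z(P))\,\alpha$ and leave the other coordinates unchanged. Define
\[
f_A=\gamma-\gamma\circ\varphi_A,\qquad\Psi_A(\xi)=1+f_A(\xi)+f_A(-\xi).
\]
\end{defn}

The function $f_A$ is supported in $\spt\chi_0$. If $\|A\|_{C^k}\leq1$, then $\varphi_A$ maps $\spt\chi_0$ into a fixed compact subset of $\CV$, where $\gamma$ is smooth. Hence $\Psi_A$ is a smooth even function on $\Gr$, and
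\begin{equation}\label{eqn:close}
\|\Psi_A-1\|_{C^k(\Gr)}\leq C\|A\|_{C^k}.
\end{equation}

\begin{prop}\label{prop:comass}
Suppose that \eqref{eqn:Beltrami} holds with $\vep'$ sufficiently small. Then
\[
\Phi_\bx(\xi)\leq\Psi_A(\xi)\qquad\text{for all }\bx\in\R^N,\ \xi\in\Gr.
\]
Equality holds on the oriented tangent planes of $Y_0$ and $Y_v$, at their base points. Conversely, equality implies that $\xi\notin-\CU$ and $\Phi_\bx(\xi)=\gamma(\xi)$.
\end{prop}

\begin{proof}
If $\xi\in-\CU$, then \eqref{eqn:close} and Lemma~\ref{lem:form}(4) give $\Psi_A(\xi)>1-\delta\geq\Phi_\bx(\xi)$. Otherwise $f_A(-\xi)=0$, and Lemma~\ref{lem:form}(1) gives
\begin{equation}\label{eqn:chain}
\Psi_A(\xi)=\gamma(\xi)+\bigl(1-\gamma(\varphi_A(\xi))\bigr)\geq\gamma(\xi)\geq\Phi_\bx(\xi).
\end{equation}
This proves the inequality and the last assertion.

For small $\vep'$, we have $\chi_0=1$ on $\CG_v$. The tangent plane $\xi$ of $Y_v$ at $(z,q)$ has coordinates
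\[
P=\Gamma(z),\qquad\alpha=\pl v(z),\qquad\beta=\db v(z),\qquad U|_{\R^{n-2}}=0.
\]
Since $\mathbf z(P)=z$ and $\db v=A\,\pl v$, the plane $\varphi_A(\xi)$ has $\beta=0$. By parts (3) and (2) of Lemma~\ref{lem:form}, both inequalities in \eqref{eqn:chain} are equalities. The same argument applies to the zero solution.
\end{proof}

To obtain uniqueness, we raise the integrand on all other planes. The set $\pm(\CG_0\cup\CG_v)$ is closed and symmetric. It is therefore the zero set of a smooth even function $\psi_0\geq0$ on $\Gr$, which we may scale to be arbitrarily small in $C^k$. Put
\begin{equation}\label{eqn:Psi}
\Psi=\Psi_A+\psi_0\qquad\text{on }\Gr.
\end{equation}

\begin{lem}\label{lem:convex}
If $\vep'$ and $\|\psi_0\|_{C^k}$ are sufficiently small, then $\Psi$ extends to a uniformly convex integrand that is $(k,\vep)$-close to area.
\end{lem}

\begin{proof}
The Grassmannian is a compact submanifold of the unit sphere of $\Lambda_n\R^N$, and it is invariant under $\xi\mapsto-\xi$. Using a symmetric tubular neighborhood and a cutoff function, extend $\Psi-1$ to an even function $f$ on the sphere with $\|f\|_{C^k}\leq C\|\Psi-1\|_{C^k(\Gr)}$. Define $\Psi(\xi)=|\xi|\bigl(1+f(\xi/|\xi|)\bigr)$. At a unit vector $\xi$, the Hessian of $\Psi$ annihilates $\xi$. On $\xi^\perp$ it equals $\mathbf I+O(\|f\|_{C^2})$. The lemma now follows from \eqref{eqn:close}.
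\end{proof}

\section{Uniqueness and the Singular Set}\label{sec:singular}

\subsection{Uniqueness of the minimizer}

We use the following elementary fact. If $f$ is a Lipschitz map from $\overline D$ to a Hermitian vector space and $f=0$ on $\pl D$, then integration by parts gives $\int_D|\db f|^2=\int_D|\pl f|^2$. Consequently, for such $f$,
\begin{equation}\label{eqn:Dirichlet}
|\db f|\leq\tfrac34|\pl f|\ \text{ a.e.}\quad\Longrightarrow\quad f=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Let $\Psi$ be given by \eqref{eqn:Psi} and Lemma~\ref{lem:convex}. We may assume that the operator norm of $A$ is at most $\frac12$. Write $T=T_v$, and let $S$ be an integral current with $\pl S=\pl T$. Since $\Phi$ is exact on $\R^N$, Proposition~\ref{prop:comass} gives
\[
\Psi(T)=T(\Phi)=S(\Phi)\leq\Psi(S).
\]
Suppose that equality holds. We show that $S=T$.

\smallskip
\textit{Step 1: the tangent planes of $S$.}
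At $\|S\|$-almost every point, $\psi_0(\vec S)=0$ and $\Psi_A(\vec S)=\Phi(\vec S)$. By Proposition~\ref{prop:comass}, it follows that $\vec S\in\CG_0\cup\CG_v$ and $\Phi(\vec S)=\gamma(\vec S)$.

Let $\Pi$ be the projection onto the $(x,q)$ variables, and let $\Delta=x(\overline D)\times[0,1]^{n-2}$. Then $\Pi_\#S=\Pi_\#T=2[\![\Delta]\!]$, because both are $n$-currents in $\R^n$ with the same boundary. Almost every tangent plane of $S$ is a positively oriented graph of bounded slope. By the area formula, $\|S\|$ is concentrated over $\Delta$, and $S$ has exactly two points, counted with multiplicity, over almost every point of $\Delta$. Denote the two points over $(x(z),q)$ by $(x(z),y_i,w_i,q)$, $i=1,2$.

At these points, the equality $\Phi(\vec S)=\gamma(\vec S)$ forces $P=\Gamma(z)$, since $\Theta(F)$ calibrates only the tangent plane of $\Sigma$. As $\Gamma$ is injective and $\vec S\in\CG_0\cup\CG_v$, the slope of $S$ in the $w$ variables is either $0$ or $\dd v(z)$.

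\smallskip
\textit{Step 2: summing over the fibers.}
Let $\psi$ be a smooth function on $\R^N$. Define $f_\psi$ on $\R^n$ as the sum of $\psi$ over the fiber of $S$, minus its sum over the fiber of $T$. Test $\pl(S-T)=0$ with $\psi\,\Pi^*\beta$, where $\beta$ is an $(n-1)$-form on $\R^n$. This shows that the weak differential of $f_\psi$ is the corresponding signed sum of the differentials of $\psi$ along the tangent planes. It is bounded, so $f_\psi$ is Lipschitz on $\R^n$. It vanishes outside $\Delta$, and hence on $\pl\Delta$.

First take $\psi=|y-F(x)|^2$ near $\Pi^{-1}(\Delta)$. Then $\dd f_\psi=0$, so $f_\psi=0$ and $y_1=y_2=F(x)$.

Next take the vector-valued function $\psi=w$, and regard $f_\psi$ as a function of $(z,q)$. Then
\[
f_\psi=w_1+w_2-v,\qquad\dd f_\psi=(e-1)\,\dd v,
\]
where $e\in\{0,1,2\}$ counts the points of the fiber with slope $\dd v$. Applying \eqref{eqn:Dirichlet} for almost every $q$ gives $w_1+w_2=v$. Hence $e=1$ almost everywhere on $\{\dd v\neq0\}$, and we may label the points so that $w_1$ has slope $0$ and $w_2$ has slope $\dd v$.

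Finally take $\psi=w\otimes w$. Write $a\odot b=a\otimes b+b\otimes a$, so that
\[
\sqrt2\,|a||b|\leq|a\odot b|\leq2|a||b|.
\]
Then
\[
f_\psi=-w_1\odot w_2,\qquad\dd f_\psi=(w_2-v)\odot\dd v=-w_1\odot\dd v.
\]
Thus $|\db f_\psi|\leq\frac1{\sqrt2}|\pl f_\psi|$, and \eqref{eqn:Dirichlet} gives $w_1\odot w_2=0$. Therefore $\{w_1,w_2\}=\{0,v\}$ almost everywhere. So $S$ and $T$ have the same fibers and the same orientation, that is, $S=T$.
\end{proof}

\subsection{The singular set}

\begin{lem}\label{lem:sing}
If $Z=\{z\in D:v(z)=0\}$ is nowhere dense, then
\[
\Sing T_v=Y_0\bigl(Z\times(0,1)^{n-2}\bigr).
\]
\end{lem}

\begin{proof}
The maps $Y_0$ and $Y_v$ are embeddings with the same injective projection to the $(x,q)$ variables. Hence $\spt T_v\setminus\spt\pl T_v$ is the part of the two sheets over the interior of $Q$. Where $v\neq0$, the sheets are locally disjoint, and both are regular. Suppose that $\spt T_v$ were a $C^1$ submanifold near a common point. Both sheets would be open in it, so they would agree near that point. Then $Z$ would have an interior point.
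\end{proof}

For both remaining proofs we use Scherk's graph
\[
F(x)=\log\frac{\cos x_2}{\cos x_1},\qquad\Omega=\bigl(-\tfrac\pi2,\tfrac\pi2\bigr)^2.
\]
Here $\lambda_2=0$, and $\dd F=(\tan x_1,-\tan x_2)$ is an embedding. Any isothermal coordinate disk with the right orientation is therefore admissible. It remains so when we regard $F$ as a map into $\R^m\supset\R$.

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Apply Theorem~\ref{thm:zero-set} to $K_1$ and $K_2$, obtaining $(A_1,v_1)$ and $(A_2,v_2)$. The map
\[
v(z)=\bigl(v_1(z),v_2(-iz)\bigr)\in\C^8
\]
satisfies \eqref{eqn:Beltrami} with $A(z)=A_1(z)\oplus(-A_2(-iz))$. Its zero set is $K_1\times K_2$, which is a nowhere dense compact subset of $D$. In particular, the curves $Y_0(\pl D)$ and $Y_v(\pl D)$ are disjoint. Apply Theorem~\ref{thm:doubling} and Lemma~\ref{lem:sing} with $n=2$, $m=1$ and $d=8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
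Take $d=4$ and $m=N-n-8\geq1$. Let $K\subset[-1,1]$ be a nowhere dense compact set whose complement in $[-1,1]$ has length less than $\ell$. Theorems~\ref{thm:zero-set} and \ref{thm:doubling} give a unique minimizer $T_v$ with $\|v\|_{C^1}\leq1$. By Lemma~\ref{lem:sing}, its singular set is the part lying over
\[
\{z\in D:\re z\in K\}\times(0,1)^{n-2}.
\]
The rest of $T_v$ has mass at most $C\ell$, while $\mathbf M(T_v)\geq1/C$. The constant $C$ depends only on $X$. It suffices to choose $\ell\leq\vep/C^2$.
\end{proof}

\begin{rmk}
Taking $K=(-\infty,0]$ in Theorem~\ref{thm:zero-set} gives two distinct smooth $\Psi$-minimizing disks in $\R^{11}$ that agree on an open set. Thus unique continuation fails for these integrands as well.
\end{rmk}

\begin{rmk}
The integrands constructed here are not real analytic, and we have not tried to minimize the codimension. Our argument does not decide almost everywhere regularity for real analytic integrands, or in codimensions two through eight.
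\end{rmk}

\end{document}
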